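\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cC{\mathcal C}
\newcommand\sT{\mathsf T}
\newcommand\free{\mathrm{free}}
\DeclareMathOperator\Var{Var}
\DeclareMathOperator\Cov{Cov}
\DeclareMathOperator\Tr{Tr}

\title{The central charge of the BKT phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
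We study the \emph{XY model} and the \emph{Villain model} on the square lattice at any temperature in the Berezinskii--Kosterlitz--Thouless regime, including the transition point. We prove that the partition function on a large rectangular torus, divided by its bulk term, converges to the partition function of the \emph{compactified free boson}. Consequently the \emph{central charge} is exactly one, and the low-lying spectrum of the transfer matrix converges, with multiplicities, to the spectrum of that conformal field theory. The main step is to show that the Gaussian free field is the only gapless degree of freedom. We do so by giving a mass to the dual height function and forcing a level line to appear.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

The planar XY and Villain models have a critical inverse temperature $\beta_c\in(0,\infty)$. Spin correlations decay exponentially for $\beta<\beta_c$ and polynomially in the \emph{BKT regime} $\beta\geq\beta_c$. Every point of this regime is predicted to be described by one particular conformal field theory, the compactified free boson, which has central charge one. The scaling dimensions of such a theory and their multiplicities are recorded in its torus partition function. We prove that the lattice partition function converges to it.

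Let $Z_{L,M}$ be the partition function on the $L\times M$ torus. Let $T_L$ be the transfer matrix of the cylinder of circumference $L$, and $\lambda_L$ its largest eigenvalue (see Subsection~\ref{sub:def}). Write $f:=\lim_L L^{-1}\log\lambda_L$ for the bulk free energy and $\eta(it):=e^{-\pi t/12}\prod_{k\geq1}(1-e^{-2\pi kt})$ for the Dedekind function.

\begin{maintheorem}\label{thm:Z}
Consider the XY model or the Villain model at $\beta\geq\beta_c$. There is a constant $K=K(\beta)\in(0,\infty)$ such that, as $L\to\infty$ and $M/L\to t\in(0,\infty)$,
\[
e^{-fLM}Z_{L,M}\longrightarrow\frac1{\sqrt{2\pi Kt}\;\eta(it)^2}\sum_{p,q\in\Z}\exp\Big(-\frac{p^2t+q^2/t}{2K}\Big).
\]
\end{maintheorem}

\begin{maintheorem}\label{thm:c}
In the same setting, the following hold.
\begin{itemize}
\item \textbf{Central charge.} We have
\[
\log\lambda_L=fL+\frac{\pi\mathbf c}{6L}+o(1/L)\qquad\text{with}\qquad\mathbf c=1.
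\]
\item \textbf{Spectrum.} Fix $p\in\Z$, and let $\lambda$ run over the eigenvalues of $T_L$ of charge $p$, counted with multiplicity. For each $k$, the $k$-th smallest of the numbers $\frac L{2\pi}\log(\lambda_L/\lambda)$ converges to the $k$-th smallest element of the multiset
\[
\Big\{\frac{p^2}{4\pi K}+\pi Kv^2+|a|+|b|\ :\ v\in\Z,\ a\text{ and }b\text{ integer partitions}\Big\}.
\]
\end{itemize}
\end{maintheorem}

The constant $K$ is the spin stiffness, the integer $v$ is the vortex number, and the partitions label the left- and right-moving spin waves. We do not compute $K$. Its predicted value at $\beta_c$ is $2/\pi$~\cite{NK} (see also~\cite{OAIa,OAIb}), and this value plays no role below.

\subsection{Background and historical context}

The BKT regime was shown to exist by Fr\"ohlich and Spencer~\cite{FS}, with later proofs in~\cite{EL,AHPS}. All these works use a dual model of integer-valued heights. Lammers~\cite{Ldich,Lbij} proved that the BKT regime is exactly the delocalised phase of the heights, and singled out the identification of the scaling limits, as theories of central charge one, as a central problem.

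The relation between the central charge and the $1/L$ correction is due to Bl\"ote, Cardy, and Nightingale~\cite{BCN} and Affleck~\cite{Aff}. The relation between scaling dimensions and eigenvalues is due to Cardy~\cite{Car}, and the limit in Theorem~\ref{thm:Z} is the Coulomb partition function of~\cite{DSZ}. Such statements are theorems for exactly solvable models, for instance the Ising and dimer models~\cite{FF,KSW}. Giuliani and Mastropietro~\cite{GM} obtained the central charge of weak perturbations of the Ising model. We know of no earlier result of this kind for a model that is neither solvable nor perturbative.

The closest recent work concerns the scaling limit of the fields. Bauerschmidt, Park, and Rodriguez~\cite{BPR} proved that the dual of the Villain model converges to the Gaussian free field (GFF) for large $\beta$. A preprint of OpenAI~\cite{OAIa} extends this to the whole delocalised phase and treats the spin fields at low temperature, and~\cite{OAIb} gives the critical exponent $1/4$ of the XY model. Park and Wu~\cite{PW} derive precise asymptotics for Villain correlations. For the six-vertex model, see~\cite{DKLM}.

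The limit of a field does not determine the central charge. Placing an independent critical Ising model next to the XY model changes neither the heights nor the spins, but raises $\mathbf c$ to $3/2$. To prove Theorems~\ref{thm:Z} and~\ref{thm:c}, one must show that no such additional sector is present in the model.

\subsection{Definitions of the two models}\label{sub:def}

Let $w(\theta)=\sum_{n\in\Z}\hat w(n)e^{in\theta}$, where
\[
\hat w(n)=I_n(\beta)/I_0(\beta)\quad\text{(XY)},\qquad\hat w(n)=e^{-n^2/2\beta}\quad\text{(Villain)}.
\]
In the first case, $w(\theta)\propto e^{\beta\cos\theta}$. The partition function on a finite graph is $\int\prod_{xy}w(\theta_x-\theta_y)\prod_x\frac{d\theta_x}{2\pi}$. The operator $T_L$ acts on functions of one row $\theta\in(\R/2\pi\Z)^{\Z/L\Z}$, with kernel
\[
b(\theta)\prod_xw(\theta_x-\theta'_x)\,b(\theta'),\qquad b(\theta)^2:=\prod_xw(\theta_x-\theta_{x+1}).
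\]
It is positive semidefinite and $Z_{L,M}=\Tr T_L^M$. A function has \emph{charge} $p$ if rotating all spins by $\alpha$ multiplies it by $e^{ip\alpha}$.

Fourier expansion turns the partition function into a sum over divergence-free integer currents. On the dual lattice these are gradients of height functions. Thus
\[
Z_{L,M}=\sum_{p,q\in\Z}Z^{p,q}_{L,M},\qquad Z^{p,q}_{L,M}:=\sum_h\prod_e\hat w(\nabla_eh),
\]
where $h:\Z^2\to\Z$ is taken modulo constants, with $h(x+L,y)=h(x,y)+p$ and $h(x,y+M)=h(x,y)+q$. The trace of $T_L^M$ over charge $p$ is $\sum_qZ^{p,q}_{L,M}$.

From now on $\Z^2$ is the lattice carrying the heights, and $\Lambda_R:=[-R,R]^2\cap\Z^2$. A set of edges is \emph{flat} if $\nabla h$ vanishes on it. Since $\hat w(0)=1$, imposing flatness amounts to deleting the dual edges from the spin model.

\subsection{External ingredients}\label{sub:ext}

Besides the Griffiths and FKG inequalities and the basic theory of reflection positivity~\cite{GJ}, we use the following results.

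\begin{enumerate}
\item[(E1)] \textbf{Logarithmic delocalisation}~\cite{Ldich,Lbij}. Let $\beta\geq\beta_c$, and impose zero boundary conditions on a square of radius $n\geq8000$. For $1\leq n'\leq n/8$, the average height on the boundary of the concentric square of radius $n'$ has variance at least $c\log(n/n')$, for some $c>0$.
\item[(E2)] \textbf{Gaussians on lattices}~\cite{RSD}. Put $\rho(S):=\sum_{x\in S}e^{-|x|^2/2}$. For lattices $\cM\subset\cL\subset\R^n$ and $x,y\in\R^n$,
\[
\rho(\cL+x)^2\rho(\cL+y)^2\leq\rho(\cL)^2\rho(\cL+x+y)\rho(\cL+x-y),\qquad
\frac{\rho(\cM+x)}{\rho(\cM)}\leq\frac{\rho(\cL+x)}{\rho(\cL)}\leq1.
\]
\item[(E3)] \textbf{Component inequalities}~\cite{Mon,Dun,KPV}. Consider a ferromagnetic XY model whose external fields lie in the closed first quadrant. Then $\Cov(\cos\theta_x,\cos\theta_y)\geq0$, $\Cov(\sin\theta_x,\sin\theta_y)\geq0$, and $\Cov(\cos\theta_x,\sin\theta_y)\leq0$.
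\item[(E4)] \textbf{Russo--Seymour--Welsh theory}~\cite{KST}. There is an increasing homeomorphism $\psi$ of $[0,1]$ with the following property. Take a positively associated bond percolation on $\Z^2$ that is invariant under all lattice symmetries. If it crosses $[-3n,3n]\times[-n,n]$ in the short direction with probability $s$, then it crosses it in the long direction with probability at least $\psi(s)$.
\item[(E5)] \textbf{Bessel weights.} There is a probability measure $\pi_\beta$ on $(0,\infty)$ with $I_n(\beta)/I_0(\beta)=\int e^{-sn^2/2}\pi_\beta(ds)$~\cite{Yor}. For small $\beta$, the potential $V=-\log I_\cdot(\beta)$ is \emph{super-Gaussian}: it is even and convex, and its second differences are non-increasing on $\Z_{\geq0}$~\cite{EL,Ldich}.
\end{enumerate}

\subsection{Innovations and proof overview}

\textbf{Part~\ref{part:1} (Sections~\ref{sec:hm}--\ref{sec:massive})} describes the Gaussian sector. Section~\ref{sec:ratio} bounds the interaction between two distant cuts by the cost of a spin wave. It compares perpendicular boundary conditions, as in~\cite{BFL}. Section~\ref{sec:massless} proves GFF convergence, using subadditivity as in stochastic homogenisation~\cite{AS}, reflection positivity (cf.~\cite{DKLM}), and a Reeh--Schlieder argument. For the Villain model, GFF convergence is due to~\cite{OAIa}. We give a proof because we need both models on specific domains. We claim no novelty for that section, whose method may overlap with~\cite{OAIa}. Section~\ref{sec:massive} adds a mass term $(A/L)^2\sum h_x^2$ and controls its divergent part, as in Wick ordering.

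\textbf{Part~\ref{part:2} (Sections~\ref{sec:cross}--\ref{sec:proofs})} contains the main argument. The mass changes the partition function by an explicit Gaussian factor. It therefore suffices to show that for large $A$, the largest eigenvalue of the massive transfer matrix carries almost the whole trace (Proposition~\ref{prop:trace}). To show this, we move the centre of the mass term up in one band and down in the neighbouring bands. The mass screens the effect of this change on the rest of the torus. Inside the bands, the change forces a level line at height zero, and no correlation of any kind passes through such a line.

Constants $c,C\in(0,\infty)$ may depend on $\beta$. We suppress integer parts, and $o(1)$ refers to $L\to\infty$.

\part{The Gaussian sector}\label{part:1}

\section{Height measures}\label{sec:hm}

\begin{definition}
Let $E$ be a finite set of oriented edges, $\cL$ a lattice, and $\nabla:\cL\to\Z^E$ a homomorphism. Let $Q$ be a positive semidefinite form on $\cL\otimes\R$ which is definite on $\ker\nabla$. The associated \emph{height measure} is
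\[
\P(h)\propto e^{-Q(h,h)/2}\prod_{e\in E}\hat w(\nabla_eh),\qquad h\in\cL.
\]
We write $\P'\preceq\P$ if $\P'$ is obtained by passing to a sublattice and increasing $Q$. An \emph{observable} is a real linear function $X$ on $\cL$, and $\Psi(X):=\log\E e^X$.
\end{definition}

\begin{lemma}\label{lem:tools}
Let $\cN\subset\cL$ be a sublattice, and put $r(x):=\P(\cN+x)/\P(\cN)$.
\begin{enumerate}
\item If $\P'\preceq\P$, then $\Psi'(X)\leq\Psi(X)$, and $r'(x)\leq r(x)$ for $x$ in the lattice of $\P'$.
\item Let $\cM\subset\Z^E$ be a lattice containing $\nabla\cL$, equipped with the zero form. For $F\in\R^E$ and $u\in\cL\otimes\R$,
\[
\Psi(\langle F,\nabla h\rangle+Q(u,h))\leq\Psi_\cM(\langle F,\cdot\rangle)+Q(u,u)/2.
\]
\item We have $\Psi(X)\geq\frac12\Var X$ and $\E\cos X\geq e^{-\frac12\Var X}$.
\item We have $r\leq1$ and $r(x+y)r(x-y)\geq r(x)^2r(y)^2$. Moreover,
\[
\Psi(X\mid\cN+x)+\Psi(-X\mid\cN+x)\geq2\Psi(X\mid\cN).
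\]
\end{enumerate}
The inequalities for $\Psi$ in \textup{(1)}, \textup{(2)}, and \textup{(4)} imply the corresponding inequalities for variances.
\end{lemma}

\begin{proof}
Suppose first that the edge weights are Gaussian, $e^{-s_en^2/2}$. Then $\P$ is proportional to $\rho$ on a Euclidean lattice, and $e^{\Psi(\langle v,\cdot\rangle)}=e^{|v|^2/2}\rho(\cL-v)/\rho(\cL)$. Adding a form $|Bh|^2$ means passing from $\cL\times\R^n$ to the subgroup $\{(h,Bh)\}$. This is covered by (E2), after approximating $B$ by rational matrices and $\R^n$ by fine lattices. So (1), (2), and (4) follow from (E2).

The first inequality in (E2) also gives $\Psi(2X)\geq4\Psi(X)$. Hence $\Psi(X)\geq4^k\Psi(2^{-k}X)\to\frac12\Var X$. By Poisson summation $\E\cos X$ has the form $\rho(\cL^*+v)/\rho(\cL^*)$, and the same argument applies to it.

By (E5), the XY case is a mixture over $s=(s_e)$. The density of $s$ with respect to $\pi_\beta^{\otimes E}$ is the Gaussian partition function, whose logarithmic derivative in $s_e$ is $-\frac12\E_s(\nabla_eh)^2$. By the Gaussian case, this density satisfies the FKG lattice condition, and $s$ is stochastically larger for the more constrained measure in (1) and (2). The quenched quantities $\Psi_s$ and $r_s$ are decreasing in $s$. Averaging gives (1) and (2), and Jensen's inequality gives (3).

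For (4), average over the law of $s$ given $\cN$. The Cauchy--Schwarz and FKG inequalities give
\[
r(x+y)r(x-y)\geq\E[r_s(x)r_s(y)]^2\geq r(x)^2r(y)^2.
\]
The same computation with $e^{\Psi_s(X\mid\cN)}$ in place of $r_s(y)$ gives the last claim.
\end{proof}

Taking $\cM=\Z^E$ in (2) makes the edges independent, and yields the \emph{moment bound}
\begin{equation}\label{eq:mom}
\Psi(\langle F,\nabla h\rangle+Q(u,h))\leq\beta|F|^2+Q(u,u)/2\qquad\text{if }\|F\|_\infty\leq1.
\end{equation}

\section{The ratio estimate}\label{sec:ratio}

\begin{lemma}[Ratio estimate]\label{lem:ratio}
Let $\P$ be the height measure dual to the spin model on a finite graph, and let $S,S'$ be sets of edges. Let $\varphi$ be a function on the spin vertices which equals $0$ on the set $U$ of endpoints of edges dual to $S$, and $1$ on the corresponding set $U'$. Then
\[
\P(S\cup S'\text{ flat})\leq e^{C|\nabla\varphi|^2}\,\P(S\text{ flat})\,\P(S'\text{ flat}).
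\]
If $|\nabla\varphi|^2$ and $\|\nabla\varphi\|_\infty$ are at most $\varepsilon\leq1$, then the prefactor may be replaced by $1+Ce^{-c/\varepsilon}$.
\end{lemma}

\begin{proof}
Let $Z(\alpha)$ be the partition function with the spins of $U$ fixed to $0$ and those of $U'$ fixed to $\alpha$. We claim that
\begin{equation}\label{eq:cross}
\frac{\P(S\cup S'\text{ flat})}{\P(S\text{ flat})\P(S'\text{ flat})}\leq\Big(\frac{Z(0)}{Z(\pi/2)}\Big)^4.
\end{equation}
A Villain edge is the limit of $k$ XY edges in series with coupling $k\beta$, so we may assume that the model is XY.

Apply a field of strength $|s|$ on $U$, in direction $0$ if $s\geq0$ and in direction $\pi/2$ if $s<0$. Do the same on $U'$ with a parameter $s'$, and let $\Phi(s,s')$ be the log-partition function. By (E3), $\partial_s\partial_{s'}\Phi\geq0$. Therefore
\[
0\leq\Phi(s,s)-\Phi(s,0)-\Phi(0,s)+\Phi(0,0)\leq\Phi(s,s)-\Phi(s,-s)-\Phi(-s,s)+\Phi(-s,-s).
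\]
As $s\to\infty$, the right side tends to $2\log(Z(0)/Z(\pi/2))$.

Apply this to the four models in which the edges dual to $S$ and to $S'$ are kept or deleted, and take the alternating sum. An edge whose endpoints are both fixed contributes a constant factor. So the limit on the right is the same for all four models, and the first three terms in the middle cancel as $s\to\infty$. What remains is \eqref{eq:cross}.

By Fourier expansion, $Z(\pi/2)/Z(0)=\E\cos(\pi J/2)$. The expectation is over currents $n$ that are divergence-free outside $U\cup U'$, and $J=\langle\nabla\varphi,n\rangle$ is the integer flux from $U$ to $U'$. Lemma~\ref{lem:tools}(3) and \eqref{eq:mom} give the first statement. Applying \eqref{eq:mom} to $\pm cJ/\varepsilon$ gives $\P(J\neq0)\leq2e^{-c/2\varepsilon}$ for small $c$, and hence the second.
\end{proof}

Let $\P'\preceq\P$. Lemma~\ref{lem:tools}(1), with $\cN=\{S\text{ flat}\}$, shows that the laws of $\nabla h|_S$ satisfy
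\begin{equation}\label{eq:dom}
\P'\leq\frac{\P'(S\text{ flat})}{\P(S\text{ flat})}\,\P.
\end{equation}
So the second part of Lemma~\ref{lem:ratio} is also a total variation bound.

Write $\P_R^\free$ for the measure on heights in $\Lambda_R$ modulo constants, and $\P^0_R$ for the measure with zero boundary conditions. The latter is obtained from the free measure on any square containing $\Lambda_R$ by making $\partial\Lambda_R$ flat. A logarithmic choice of $\varphi$ gives the following.

\begin{corollary}[Mixing]\label{cor:mix}
The gradient laws on growing squares converge to a measure $\mu$ which is invariant under all lattice symmetries. On $\Lambda_r$, the gradient laws of $\P^\free_R$, $\P^0_R$, and $\mu$ are within total variation distance $C(r/R)^c$ of one another.
\end{corollary}

Given the heights on a line of symmetry of a square, the two halves are independent and identically distributed. Thus $\P_R^\free$ and $\mu$ are reflection positive for horizontal, vertical, and diagonal reflections through vertices.

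\begin{corollary}[A priori bound]\label{cor:apriori}
For each $t>0$ there is $C_t$ such that $Z_{L,M}\leq C_t\lambda_L^M$ for all large $L$ and all $M\geq tL$.
\end{corollary}

\begin{proof}
Let $z(n)=\langle b,T_L^{n-1}b\rangle$ be the partition function of a free cylinder with $n$ rows. Apply Lemma~\ref{lem:ratio} to two flat rows at distance $a=\lfloor M/2\rfloor$, with a piecewise linear $\varphi$. This gives
\[
Z_{L,M}\leq C_t\,\frac{z(M)^2}{z(a)z(M-a)}.
\]
Since $T_L$ is positive semidefinite, $z(M)\leq\lambda_L^{M-a}z(a)$ and $z(M)\leq\lambda_L^az(M-a)$.
\end{proof}

\section{The massless limit}\label{sec:massless}

We rescale space by $1/L$. For a bounded, compactly supported, piecewise continuous vector field $F$, put
\[
X_F:=L^{-1}\sum_e(F(e/L)\cdot e)\,\nabla_eh.
\]
For a Lipschitz and piecewise $C^1$ function $u$, put $X_u:=\sum_e\nabla_eu(\cdot/L)\,\nabla_eh$. By \eqref{eq:mom}, it differs negligibly from $X_{\nabla u}$.

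Let $K_\ell$ be $\ell^{-2}$ times the variance of the sum of all horizontal gradients in a free square with $\ell^2$ vertices.

\begin{lemma}[Upper bound]\label{lem:upper}
The limit $K:=\lim_\ell K_\ell$ exists in $(0,\infty)$. For every height measure on a piece of the square lattice or on a torus,
\begin{equation}\label{eq:upper}
\Psi(X_F+Q(u,h))\leq\frac K2\int|F|^2+\frac12Q(u,u)+o(1),
\end{equation}
where the error is uniform in the measure. The same bound holds for $\mu$.
\end{lemma}

\begin{proof}
Tile the lattice by squares with $\ell^2$ vertices. Apply Lemma~\ref{lem:tools}(2), where $\cM$ only requires zero circulation around the faces inside the tiles. The tiles and the remaining edges are then independent. The horizontal and vertical sums in a tile are uncorrelated by symmetry. A second-order expansion at fixed $\ell$ gives \eqref{eq:upper} with $K_\ell+C/\ell$ in place of $K$.

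Taking $F=e_1$ on a large free square and using Lemma~\ref{lem:tools}(3), we get $\limsup_nK_n\leq K_\ell+C/\ell$. So the limit exists and \eqref{eq:upper} follows. The average in (E1) with $n=L$ and $n'=L/8$ is, up to a negligible error, of the form $X_F$ for a fixed $F$. Hence $K>0$.
\end{proof}

Call the observable in \eqref{eq:upper} \emph{saturated} if its variance is $K\int|F|^2+Q(u,u)+o(1)$. By the parallelogram law and the upper bound, saturated observables form a vector space, and this space is closed under approximation of $(F,u)$ in the corresponding norm. By \eqref{eq:upper} and Lemma~\ref{lem:tools}(3), \emph{the Laplace transform of a saturated observable converges to that of a Gaussian}.

\begin{lemma}\label{lem:plane}
For $u\in C_c^\infty(\R^2)$, the observable $X_u$ is saturated under $\mu$.
\end{lemma}

\begin{proof}
We first work in macroscopic free squares, and call $v$ saturated when $X_v$ is. Linear functions are saturated by the definition of $K$. Two operations preserve saturation.
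\begin{itemize}
\item \emph{Restriction to a subsquare.} Cut along the boundary of the subsquare, using Lemma~\ref{lem:tools}(2), and bound the exterior part as in Lemma~\ref{lem:upper}.
\item \emph{Halving.} Suppose that $v$ is odd under a reflection $\Theta$ of the square, and let $v_+$ be $v$ times the indicator of one half. Reflection positivity gives
\[
\Var(X_{v_+}+X_{v_+\circ\Theta})\geq\Var(X_{v_+}-X_{v_+\circ\Theta})=\Var X_v.
\]
So $v_++v_+\circ\Theta$ is saturated, and therefore so is $v_+$.
\end{itemize}
Halving along the diagonals shows that $|x_1+x_2|-|x_1-x_2|$ is saturated. This function is odd in each coordinate. Halving twice more shows that $g(x)=\min(x_1,x_2)\vee0$ is saturated. By restriction from larger squares, all translates of $g$ are saturated. Since $\partial_1\partial_2(\partial_1+\partial_2)g=\delta_0$, we have $u=g*\partial_1\partial_2(\partial_1+\partial_2)u$. Thus $u$ is saturated in every free square containing its support. Let the square grow, and use Corollary~\ref{cor:mix} and \eqref{eq:mom}.
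\end{proof}

\begin{lemma}\label{lem:dir}
For $u\in C_c^\infty((-\frac12,\frac12)^2)$, the observable $X_u$ is saturated under $\P^0_L$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. Let $S_1,\dots,S_4$ be the top, bottom, right, and left sides of $\partial\Lambda_L$, each shortened by $\delta L$ at both ends. Put
\[
\chi_i:=1_{\{S_i\text{ flat}\}}/\mu(S_i\text{ flat}),\qquad Y:=X_u^2-\mu(X_u^2).
\]
A \emph{placement} is a choice of macroscopic translates of the four segments, at positive distance from each other and from $[-\frac12,\frac12]^2$. Call it \emph{null} if $\mu(Y\chi_1\chi_2\chi_3\chi_4)\to0$ for all its lattice approximations. We show that the original placement is null.

Suppose that a horizontal, vertical, or diagonal line strictly separates the five objects into two groups. Each group defines a vector in the Hilbert space associated with reflection in that line. The norms of these vectors are bounded as $L\to\infty$. Indeed, by Lemma~\ref{lem:ratio} the product of the $\chi_i$ and their mirror images has bounded expectation, and \eqref{eq:mom} bounds the moments of $Y$ given that the segments are flat. This has two consequences.
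\begin{enumerate}
\item A placement with all four segments in $\{x_1<-\frac23\}$ is null. To see this, reflect in $\{x_1=-\frac35\}$. The squared norm of $Y$ is the covariance of $X_u^2$ and $X_{u\circ\Theta}^2$. It tends to zero, because Lemma~\ref{lem:plane} makes $X_u$ and $X_{u\circ\Theta}$ asymptotically independent Gaussians.
\item Suppose that such a line separates one segment from all other objects. Move this segment away by a macroscopic distance $s$, in the direction normal to the line. Translation by an even number of steps is a positive self-adjoint contraction. So $\mu(Y\chi_1\cdots\chi_4)$ is the Laplace transform in $s$ of a signed measure of bounded total variation. Every subsequential limit is analytic on an open half-line containing $s=0$. Hence, if the moved placement is null for all large $s$, then so is the unmoved one.
\end{enumerate}

Now move $S_1$ in the direction $(0,1)$ and then $(-1,1)$. Move $S_2$ in the direction $(0,-1)$ and then $(-1,-1)$. Finally move $S_3$ in the directions $(1,0)$, $(1,1)$, $(0,1)$, and $(-1,1)$, in this order. If each distance is large enough in terms of the earlier ones, then (2) applies to every move and the final placement satisfies (1). Working backwards, the original placement is null. Since $\mu(\chi_1\cdots\chi_4)\geq1$ by the Ginibre inequality, we get
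\[
\mu(X_u^2\mid S_1,\dots,S_4\text{ flat})\to K\int|\nabla u|^2.
\]

It remains to close the four corners. The conditioned measure is dual to a spin model with some edges deleted. Apply Lemma~\ref{lem:ratio} and \eqref{eq:dom} to it, with $S$ the edges near the support of $u$, with $S'$ the corners, and with $\varepsilon=C/\log(1/\delta)$. Making the corners flat changes the law of $X_u$ by at most $C\delta^c$ in total variation. Let $\delta\to0$.
\end{proof}

\section{The massive limit}\label{sec:massive}

Fix $A\geq0$ and put $m:=A/L$. A \emph{domain} is one of the following, at macroscopic size: a torus with periodic heights, such a torus with some rows or bands of rows fixed to zero, or a square with zero boundary conditions. Heights are extended periodically or by zero. The \emph{massive measure} has $Q(h,h)=m^2\sum_xh_x^2$.

Let $h_j(x)$ be the average of $h$ over $x+[0,2^j)^2$. Let $\gamma_j(x)$ be the empirical variance of the four numbers $h_j(x+z)$, $z\in\{0,2^j\}^2$. Their mean is $h_{j+1}(x)$, so that
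\begin{equation}\label{eq:scales}
\sum_xh_x^2=\sum_xh_J(x)^2+\sum_{j<J}\sum_x\gamma_j(x).
\end{equation}
Each $\gamma_j(x)$ is an average of squares of observables $\langle F,\nabla h\rangle$ with $|F|\leq C$.

\begin{lemma}[Short-distance estimate]\label{lem:uv}
Consider a height measure on a domain with $N$ vertices, whose form satisfies $0\leq Q(h,h)\leq m^2\sum h_x^2$. For $2^j\leq L/4$,
\[
L^{-2}\Big|\E\sum_x\gamma_j(x)-N\mu(\gamma_j)\Big|\leq C(2^j/L)^c.
\]
The constant $C$ depends only on $\beta$, the shape of the domain, and an upper bound on $A$.
\end{lemma}

\begin{proof}
Let $\P_R^{0,m}$ be the massive version of $\P^0_R$. For $m>0$, set
\[
D:=\max_{R\leq1/m}R^{-2}\sum_x\big(\E^0_Rh_x^2-\E^{0,m}_Rh_x^2\big)<\infty,
\]
and set $D:=0$ for $m=0$. For $R\leq1/m$, the two relative entropies between $\P^0_R$ and $\P_R^{0,m}$ sum to at most $m^2R^2D/2$.

Let $X$ be an observable appearing in $\gamma_j(x)$. Suppose that $2^{j+2}\leq R\leq1/m$ and that $x+\Lambda_R$ fits in the domain. Lemma~\ref{lem:tools} gives $\E^{0,m}_RX^2\leq\E X^2\leq\E_R^\free X^2$. Corollary~\ref{cor:mix}, Pinsker's inequality, and the fourth moment bound from \eqref{eq:mom} then give
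\begin{equation}\label{eq:uv}
|\E X^2-\mu(X^2)|\leq C(2^j/R)^c+C(m^2R^2D)^{1/4}.
\end{equation}

We first bound $D$. Take a square of radius $R_0\leq1/m$ and use \eqref{eq:scales} with $2^J\approx R_0$. Apply \eqref{eq:uv} to both the massless and the massive measure, with $R=(2^jR_0)^{1/2}$, so that $m^2R^2\leq2^j/R_0$. The points near the boundary form a fraction $C(2^j/R_0)^{1/2}$ and contribute $O(1)$ each. The last few scales also contribute $O(1)$ per point. Summing over $j$ gives $D\leq C+CD^{1/4}$, so $D\leq C$.

The lemma follows in the same way from \eqref{eq:uv} with $R=(2^jL)^{1/2}$. For the boundedly many $j$ for which this $R$ is not admissible, the claim follows from \eqref{eq:mom}.
\end{proof}

Let $\cE(u):=\int K^{-1}|\nabla u|^2+A^2u^2$, and let $G$ be the inverse of $-K^{-1}\Delta+A^2$ on the rescaled domain, with its zero boundary conditions.

\begin{proposition}[Gaussian limit]\label{prop:gauss}
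Consider the massive measure on a domain, with $A>0$ if there is no boundary. For every bounded piecewise continuous function $g$,
\[
\Psi\Big(L^{-2}\sum_xg(x/L)h_x\Big)\to\frac12\int g\,Gg.
\]
\end{proposition}

\begin{proof}
For smooth $u$ supported away from the boundary, put
\[
Y_u:=K^{-1}X_u+m^2\sum_xu(x/L)h_x.
\]
Saturation of $Y_u$ means that $\Var Y_u\to\cE(u)$. It suffices to prove this. Indeed, $Y_u$ corresponds to $g=(-K^{-1}\Delta+A^2)u$, such functions are dense in $H^{-1}$, and \eqref{eq:mom} controls the error.

By a partition of unity we may assume that $u$ is supported in the middle half of a small square inside the domain. By Lemma~\ref{lem:tools}(1), it then suffices to treat that square with zero boundary conditions. For $A=0$ this is Lemma~\ref{lem:dir}, so the proposition holds for $A=0$.

For $A>0$, compare the massive measure on the square with the one whose form is $m^2\sum h_J(x)^2$, where $2^J/L\to\delta$ along a subsequence. By \eqref{eq:scales} and Lemma~\ref{lem:uv}, their two relative entropies sum to at most $C\delta^c$. The second measure is the massless one, reweighted by a bounded function which can be approximated in $L^1$ by a continuous function of finitely many macroscopic observables. By the case $A=0$, it converges to the Gaussian field with the corresponding smoothed mass term. Letting $\delta\to0$ and using \eqref{eq:mom} gives $\Var Y_u\to\cE(u)$.
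\end{proof}

\part{Absence of other sectors}\label{part:2}

\section{The crossing estimate}\label{sec:cross}

In the XY case, replace every edge of the height graph by $k$ edges in series with weight $I_n(\beta/k)$. This does not change the law of the original heights. By (E5), we may thus assume in both cases that the edge weights are $e^{-V}$ with $V$ super-Gaussian. Masses and fields act on the original vertices only.

Given $h$, open each edge $xy$ with $h_xh_y>0$ independently with probability
\[
1-e^{V(h_x-h_y)-V(|h_x|+|h_y|)},
\]
and call the resulting percolation $\omega$. A closed edge has joint weight $e^{-V(|h_x|+|h_y|)}$. Given $|h|$, the signs form an Ising model with couplings
\[
J_{xy}=\tfrac12\big[V(|h_x|+|h_y|)-V(|h_x|-|h_y|)\big],
\]
and $\omega$ is its random-cluster representation. The next lemma is the absolute-value FKG inequality of~\cite{LO}, with an external field added.

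\begin{lemma}\label{lem:abs}
Consider this model with even single-site weights and a field $e^{\sum g_xh_x}$.
\begin{enumerate}
\item If $g\geq0$, then multiplying the weights by non-increasing functions of $|h_x|$ decreases $|h|$ stochastically. If $g=0$, it decreases the pair $(|h|,\omega)$.
\item Replacing $g$ by $|g|$ increases $|h|$ stochastically.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to single-site factors, the weight of $a=|h|$ is
\[
Z_{\mathrm{Ising}}\big(J(a),(g_xa_x)_x\big)\prod_{xy}e^{-[V(a_x+a_y)+V(a_x-a_y)]/2}.
\]
The product is log-supermodular because $V$ is super-Gaussian. The couplings are increasing and supermodular in $a$ because $V$ is convex. For $g\geq0$, the Griffiths inequalities show that the first and second derivatives of $\log Z_{\mathrm{Ising}}$ in the couplings and fields are nonnegative. So $|h|$ satisfies the FKG lattice condition. Together with the monotonicity of the random-cluster model in its couplings, this gives (1).

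Griffiths' comparison inequality $\langle\sigma_S\rangle_{|g|}\geq|\langle\sigma_S\rangle_g|$ shows that the ratio of the weights for $|g|$ and for $g$ is increasing in $a$. This gives (2).
\end{proof}

Let $\P_A$ be the massive measure on the $L\times L$ torus.

\begin{lemma}[Crossing estimate]\label{lem:crossing}
For each $\varepsilon>0$ there is an integer $H$ such that, for all $A\geq1$,
\[
\limsup_{L\to\infty}\P_A\big(\text{some $\omega$-open path in $\{|h|>H\}$ has diameter at least $L/20$}\big)\leq\varepsilon.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:abs} we may take $A=1$. Open paths have constant sign, so it suffices to bound the probability of a lattice path of this diameter in $\{h>H\}$.

Put $n=\varrho L$, with $\varrho$ small. The edges with both endpoints in $\{h>H\}$, lifted to $\Z^2$, form a symmetric percolation. It is positively associated because the potential is convex. A path as above crosses one of $O(\varrho^{-2})$ copies of $[-3n,3n]\times[-n,n]$ in the short direction. Let $\mathcal O$ be the event that $\{h>H\}$ contains a circuit in $\Lambda_{3n}$ surrounding $\Lambda_{n-1}$. By (E4) and the FKG inequality, it is enough to show that $\limsup_L\P_1(\mathcal O)\to0$ as $H\to\infty$.

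Let $\bar h$ be the average of $h$ on $\Lambda_{n-1}$. Condition on the outermost such circuit and on its exterior. The field inside dominates $H+h'$, where $h'$ has the massive law with zero boundary conditions on the circuit, reweighted by $e^\tau$ with $\tau=-Hm^2\sum h'_x$. Before reweighting, \eqref{eq:mom} gives, for large $L$,
\[
\Psi(2\tau)\leq100\varrho^2H^2,\qquad\P(\bar h'\leq-H/2)\leq e^{-cH^2}.
\]
Here $c$ does not depend on $\varrho$ or on the circuit. Since $\E e^\tau\geq1$, the Cauchy--Schwarz inequality gives
\[
\P_1(\bar h\leq H/2\mid\mathcal O)\leq e^{50\varrho^2H^2-cH^2/2}.
\]
Fix $\varrho$ so that the exponent is negative. For large $H$ we get $\P_1(\mathcal O)\leq2\P_1(\bar h>H/2)$. By the mass term in \eqref{eq:mom}, this is at most $2e^{-c\varrho^2H^2}$.
\end{proof}

\section{The trace estimate}\label{sec:trace}

\begin{lemma}[Screening]\label{lem:screen}
Let $\P$ be $\P_A$, possibly conditioned to vanish on one row. Let $S$ be a row or a band of rows. Let $g$ be a fixed bounded piecewise continuous function of the vertical coordinate, supported at positive distance from the rescaled set $S$. Put $\tau=m^2\sum_xg(x/L)h_x$. Then
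\[
\lim_{A\to\infty}\lim_{L\to\infty}\big[\Psi(\tau)-\Psi(\tau\mid h|_S=0)\big]=0.
\]
\end{lemma}

\begin{proof}
Let $u=G(A^2g)$. By Proposition~\ref{prop:gauss}, the inner limit is half the least value of $\cE$ among the admissible functions that agree with $u$ on $S$. We have $|u|\leq\|g\|_\infty$, and $u''=KA^2u$ away from the support of $g$ and the boundary. So $u$ and $u'$ are exponentially small in $A$ near $S$. Multiplying $u$ by a fixed cutoff gives a competitor whose energy tends to zero.
\end{proof}

Let $\sT$ be the transfer matrix of the massive periodic heights, with the weight of each row split evenly between its two steps. It is a positive semidefinite trace-class operator on $\ell^2(\Z^{\Z/L\Z})$ with a positive kernel. Thus $Z_A(M):=\Tr\sT^M$ is the massive partition function on the $L\times M$ torus.

\begin{proposition}[Trace estimate]\label{prop:trace}
We have
\[
\lim_{A\to\infty}\limsup_{L\to\infty}\frac{\Tr\sT^L}{\|\sT\|^L}=1.
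\]
\end{proposition}

\begin{proof}
Let $a=\lfloor L/2\rfloor$. Let $\mathcal D$ and $\mathcal D'$ be the events that $h$ vanishes on row $0$ and on row $a$, respectively. With $z(n):=\sT^n(0,0)$,
\[
\P_A(\mathcal D)=\frac{z(L)}{\Tr\sT^L},\qquad\P_A(\mathcal D\mid\mathcal D')=\frac{z(a)z(L-a)}{z(L)}\geq\frac{z(L)}{\|\sT\|^L}.
\]
The inequality holds as in Corollary~\ref{cor:apriori}. It therefore suffices to prove that, for each $\varepsilon>0$, all large $A$, and then all large $L$,
\begin{equation}\label{eq:goal}
\P_A(\mathcal D)\geq(1-7\varepsilon)\,\P_A(\mathcal D\mid\mathcal D').
\end{equation}

Choose $H$ as in Lemma~\ref{lem:crossing}; it does not depend on $A$. For a function $\zeta$ of the row $y$, let $\P^\zeta$ be the measure with mass term $m^2\sum(h-\zeta)^2$. This is $\P_A$ reweighted by $\exp(m^2\sum\zeta h)$. We take
\[
\zeta(y)=\begin{cases}H&\text{if }|y-a|\leq L/8,\\-H&\text{if }L/8<|y-a|\leq L/4,\\0&\text{otherwise.}\end{cases}
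\]
Let $\cC$ be the union of the $\omega$-clusters of the vertices of row $a$.

\emph{Step 1: under $\P^\zeta$, the set $\cC$ avoids row $0$ with probability at least $1-6\varepsilon$.} Consider the three bands
\[
B_0=\{|y-a|\leq L/16\},\qquad B_\pm=\{5L/32\leq\pm(y-a)\leq7L/32\}.
\]
If $\cC$ reaches row $0$, then a negative open path crosses half of $B_0$, or a positive open path crosses $B_+$ or $B_-$. We bound the first event by $2\varepsilon$. The other two are handled in the same way, with $-H$ in place of $H$.

Under the measure $\P^H$ with constant centre $H$, the field $h-H$ has law $\P_A$. An edge with negative endpoints is more likely to be open for $h-H$ than for $h$. So a negative open path for $h$ yields, in the obvious coupling, an open path for $h-H$ on which $|h-H|>H$. By Lemma~\ref{lem:crossing}, the event has $\P^H$-probability at most $\varepsilon+o(1)$.

In terms of the field $h-H$, the measure $\P^\zeta$ is $\P_A$ reweighted by $e^\tau$, where $\tau$ is as in Lemma~\ref{lem:screen} with $g=\zeta-H$. This function vanishes near $B_0$. Let $\varpi(\xi)$ be the resulting density of the configuration $\xi$ on $B_0$. Lemma~\ref{lem:tools}(4) and the symmetry $h\mapsto-h$ give
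\[
\varpi(\xi)\varpi(-\xi)\geq e^{-2\Delta},\qquad\Delta:=\Psi(\tau)-\Psi(\tau\mid h|_{B_0}=0).
\]
Hence $-\E_A\log\varpi\leq\Delta$. By Lemma~\ref{lem:screen} and Pinsker's inequality, $\P^\zeta$ and $\P^H$ are within total variation distance $\varepsilon/2$ on $B_0$ when $A$ is large. This proves Step~1.

\emph{Step 2: decoupling.} Condition on $\cC$ and on $h|_\cC$, and suppose that $\cC$ avoids row $0$. Every edge $xy$ with $x\in\cC$ and $y\notin\cC$ is closed, so it has weight $e^{-V(|h_x|+|h_y|)}$. By convexity, this is $e^{-V(h_y)}$ times a non-increasing function of $|h_y|$.

We now apply Lemma~\ref{lem:abs} three times. First replace $\zeta$ by $|\zeta|$. Then remove the non-increasing factors, which leaves zero boundary conditions on $\cC$. Finally release the vertices of $\cC$ that are not in row $a$. Each operation increases $|h|$ outside $\cC$, and $\mathcal D$ is a decreasing event. Together with Step~1, this gives
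\[
\P^\zeta(\mathcal D)\geq(1-6\varepsilon)\,\P^{|\zeta|}(\mathcal D\mid\mathcal D').
\]

\emph{Step 3: removing the tilts.} Conditioning on $\mathcal D$ decreases Laplace transforms, by Lemma~\ref{lem:tools}(1). So $\P_A(\mathcal D)\geq\P^\zeta(\mathcal D)$. The function $|\zeta|$ vanishes near row $0$. Lemma~\ref{lem:screen}, applied to $\P_A(\,\cdot\mid\mathcal D')$, therefore gives
\[
\P^{|\zeta|}(\mathcal D\mid\mathcal D')\geq(1-\varepsilon)\,\P_A(\mathcal D\mid\mathcal D')
\]
for large $A$. This proves \eqref{eq:goal}.
\end{proof}

Let $\hat\sT:=\sT/\|\sT\|$, and let $\Pi$ be the projection on its positive top eigenvector. The proposition says that there are $\varepsilon_A\to0$ such that, for large $L$,
\begin{equation}\label{eq:pure}
\|\hat\sT^M-\Pi\|_{\mathrm{trace}}\leq\varepsilon_A\qquad\text{for all }M\geq L.
\end{equation}

\section{Proof of Theorems~\ref{thm:Z} and~\ref{thm:c}}\label{sec:proofs}

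\subsection{The periodic sector}

With $\omega_k:=(4\pi^2k^2+KA^2)^{1/2}$, define
\[
\cG_A(t):=-\sum_{k\in\Z}\log(1-e^{-t\omega_k}),\qquad
\cG(t):=-\tfrac12\log(2\pi Kt)-2\sum_{k\geq1}\log(1-e^{-2\pi kt}).
\]

\begin{lemma}\label{lem:periodic}
If $M/L\to t>1$, then $\lambda_L^{-M}Z^{0,0}_{L,M}\to e^{\cG(t)}$.
\end{lemma}

\begin{proof}
Take a second torus, with $M'/L\to t'>1$. For a quantity $\phi$ depending on the torus, put $[\phi]:=\phi(t)/t-\phi(t')/t'$, where the exact aspect ratios are used for lattice quantities. Terms proportional to the area vanish in $[\phi]$. We compute $[\log Z^{0,0}]$ by letting the mass run from $0$ to $\infty$.

\emph{Intermediate masses.} We have
\[
\partial_{A^2}[\log Z_A]=-\tfrac12\big(\E_{A,t}h_0^2-\E_{A,t'}h_0^2\big),
\]
where the subscripts indicate the mass and the torus. Use \eqref{eq:scales} with $2^J\approx\delta L$. By Lemma~\ref{lem:uv}, the terms with $j<J$ contribute $O(\delta^c)$ to the difference. The remaining term converges by Proposition~\ref{prop:gauss}. Letting $\delta\to0$, we find that the difference converges to its Gaussian counterpart, and it is bounded for $A$ in compact subsets of $(0,\infty)$.

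The $k$-th horizontal Fourier mode of the Gaussian field has variance $\frac K{2\omega_k}\coth\frac{t\omega_k}2$. So the limit of the derivative is $\partial_{A^2}[\cG_A]$. Hence, for $0<a<A$,
\begin{equation}\label{eq:mid}
[\log Z_A]-[\log Z_a]\to[\cG_A]-[\cG_a].
\end{equation}

\emph{Small masses.} Summing over the additive constant in $h$ gives
\[
Z_a=\sqrt{2\pi/(a^2t)}\,\big(1+O(e^{-c/a^2})\big)\,Z^{0,0}\,\E e^{-Q'/2},\qquad Q':=(a/L)^2\sum_x(h_x-\bar h)^2.
\]
Here $\bar h$ is the average height and $\E$ is the massless periodic measure. By Jensen's inequality, $-2\log\E e^{-Q'/2}$ lies between the expectations of $Q'$ before and after reweighting by $e^{-Q'/2}$. By Lemma~\ref{lem:uv} and \eqref{eq:mom}, both equal $a^2t(u_L+O(1))$, where $u_L=\sum_{2^j\leq L/4}\mu(\gamma_j)$ does not depend on the torus. Therefore
\[
[\log Z_a]-[\log Z^{0,0}]=\big[\tfrac12\log(2\pi/(a^2t))\big]+O(a^2).
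\]
Likewise, $\cG_a(t)-\cG(t)=\frac12\log(2\pi/(a^2t))+O(a)$.

\emph{Large masses.} By \eqref{eq:pure}, $|[\log Z_A]|\leq\varepsilon_A$, and $\cG_A\to0$ as $A\to\infty$. Combining the three regimes gives
\begin{equation}\label{eq:slope}
[\log Z^{0,0}]\to[\cG].
\end{equation}

It remains to fix the normalisation. On the second torus, $(0,0)$ is the most likely value of $(p,q)$ by Lemma~\ref{lem:tools}(4), and $p$ and $q$ have variance at most $Ct'$. So $Z^{0,0}\geq cZ/t'$. By Corollary~\ref{cor:apriori},
\[
\log Z^{0,0}_{L,M'}=M'\log\lambda_L+O(1+\log t').
\]
Also $\cG(t')=O(1+\log t')$. Insert these bounds in \eqref{eq:slope} and let $t'\to\infty$.
\end{proof}

\subsection{The winding sectors}

\begin{lemma}\label{lem:winding}
If $M/L\to t>1$, then $\liminf Z^{0,1}_{L,M}/Z^{0,0}_{L,M}\geq e^{-1/(2Kt)}$.
\end{lemma}

\begin{proof}
Let $\zeta$ increase linearly from $0$ to $1$ over the first $M-L$ rows, and equal $1$ on the last $L$ rows. Consider the lattice of heights with $p=0$ and arbitrary $q$, with the form $m^2\sum g^2$, where $g:=h-q\zeta$. Let $R_A$ be the ratio of the probabilities of $q=1$ and $q=0$. It is non-increasing in $A$ by Lemma~\ref{lem:tools}(1), and it tends to $R_0:=Z^{0,1}/Z^{0,0}$ as $A\to0$.

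In rescaled coordinates, put
\[
e_A:=\min_{g\text{ periodic}}\frac12\int_0^t\big(K^{-1}(\zeta'+g')^2+A^2g^2\big),
\]
and let $g_A$ be the minimiser for $A>0$. Then $e_0=1/(2Kt)$, and $e_A$ increases to $e_\infty:=\int_0^t\zeta'^2/2K$.

\emph{Large masses.} Let $B$ be the product of the transfer matrices along the ramp, each divided by $\|\sT\|$, followed by the shift of all heights by one. By \eqref{eq:mom}, moving the centre of the mass term to a constant does not increase $\Tr\sT^n$ for any $n$. So it does not increase $\|\sT\|$. Since the kernel between consecutive rows is positive semidefinite, it follows that $\|B\|\leq1$. Put $\kappa:=\Tr(B\Pi)\geq0$. By \eqref{eq:pure},
\[
R_A=\frac{\Tr(B\hat\sT^L)}{\Tr\hat\sT^M}\geq\frac{\kappa-\varepsilon_A}{1+\varepsilon_A},\qquad
\kappa^2\geq\Tr(B\hat\sT^LB^*\hat\sT^L)-3\varepsilon_A.
\]
Up to the factor $\|\sT\|^{2M}\leq Z_A(2M)$, the last trace is a partition function of \emph{periodic} heights on the $L\times2M$ torus, with a centre that goes up the ramp and down again. By Proposition~\ref{prop:gauss}, its ratio to $Z_A(2M)$ converges to the exponential of minus the minimal Gaussian energy. Testing with the centre itself bounds this energy by $2e_\infty$. Hence
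\begin{equation}\label{eq:RA}
\liminf_{A\to\infty}\liminf_{L\to\infty}R_A\geq e^{-e_\infty}.
\end{equation}
The value $q=0$ is the most likely one, and $q$ has bounded variance. By \eqref{eq:RA} and monotonicity, $\P(q=1)$ is thus bounded below as $L\to\infty$, for every $A>0$.

\emph{Removing the mass.} For smooth periodic $u$, let $Y_u=K^{-1}X_u+m^2\sum ug$. Lemmas~\ref{lem:upper} and~\ref{lem:tools}(4) give
\[
\cE(u)+o(1)\geq\Var Y_u\geq\Var(Y_u\mid q=0)+\P(q=1)\,\E(Y_u\mid q=1)^2.
\]
The conditional variance tends to $\cE(u)$ by Proposition~\ref{prop:gauss}. So $\E(Y_u\mid q=1)\to0$ for every $u$. This is the weak form of the Euler--Lagrange equation for $g_A$. It follows that $\E(g\mid q=1)$, tested against any smooth function, converges to $g_A$. Using Lemma~\ref{lem:tools}(4) again,
\begin{align*}
-\partial_{A^2}\log R_A&=\frac1{2L^2}\sum_x\big(\E(g_x^2\mid q=1)-\E(g_x^2\mid q=0)\big)\\
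&\geq\frac1{2L^2}\sum_x\E(g_x\mid q=1)^2.
\end{align*}
The lower limit of the right side is at least $\frac12\int g_A^2=\partial_{A^2}e_A$. By Fatou's lemma,
\[
\liminf_L(\log R_0-\log R_A)\geq e_A-e_0.
\]
Combine this with \eqref{eq:RA} and let $A\to\infty$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{thm:Z} and~\ref{thm:c}]
Let $M/L\to t>0$. Along a subsequence, the limits
\[
r_t(p,q):=\lim\frac{Z^{p,q}_{L,M}}{Z^{0,0}_{L,M}}\exp\Big(\frac{p^2t+q^2/t}{2K}\Big)
\]
exist. They are bounded uniformly in $(p,q)$. Indeed, $p$ and $q$ are of the form $X_F$ with constant $F$, so \eqref{eq:upper} and Chernoff's bound control the probability of $(p,q)$, while the probability of $(0,0)$ is bounded below.

The exponent is a quadratic form, so Lemma~\ref{lem:tools}(4) gives
\begin{equation}\label{eq:para}
r_t(x+y)r_t(x-y)\geq r_t(x)^2r_t(y)^2.
\end{equation}
In particular $r_t(2x)\geq r_t(x)^4$, and boundedness forces $r_t\leq1$. By Lemmas~\ref{lem:periodic} and~\ref{lem:winding},
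\begin{equation}\label{eq:sector}
\lambda_L^{-M}Z^{0,q}_{L,M}\to\exp\big(\cG(t)-q^2/(2Kt)\big)\qquad\text{for }q\in\{0,1\}\text{ and }t>1.
\end{equation}

We extend \eqref{eq:sector} to all $t>0$. Let $T_{L,\alpha}$ be the spin transfer matrix with a twist $\alpha$ on one edge of each row, restricted to charge zero. It is positive semidefinite, and $\Tr T_{L,\alpha}^M=\sum_qe^{iq\alpha}Z^{0,q}_{L,M}\leq Z_{L,M}$ for all $M$. So its spectrum lies in $[0,\lambda_L]$. Inverting the Fourier series writes $\lambda_L^{-M}Z^{0,q}_{L,M}$ as the Laplace transform, at $M/L$, of a complex measure on $[0,\infty)$. This measure is dominated by the one for $q=0$. By Corollary~\ref{cor:apriori}, these transforms are holomorphic and locally bounded on $\{\operatorname{Re}t>0\}$, uniformly in $L$. Vitali's theorem gives \eqref{eq:sector} for all $t>0$.

Thus $r_t(0,1)=1$, and exchanging the two axes gives $r_t(1,0)=1$. By \eqref{eq:para} and $r_t\leq1$, the set $\{r_t=1\}$ is a subgroup of $\Z^2$. So $r_t\equiv1$, and for all $p$, $q$, and $t$,
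\begin{equation}\label{eq:all}
\lambda_L^{-M}Z^{p,q}_{L,M}\to\exp\Big(\cG(t)-\frac{p^2t+q^2/t}{2K}\Big).
\end{equation}
By \eqref{eq:mom}, $(p,q)$ has uniformly exponential tails, so these limits may be summed.

\emph{The spectrum.} Sum \eqref{eq:all} over $q$ and apply Poisson summation. The trace of $(T_L/\lambda_L)^M$ over charge $p$ converges to
\[
\prod_{k\geq1}(1-e^{-2\pi kt})^{-2}\sum_{v\in\Z}\exp\Big(-2\pi t\Big(\frac{p^2}{4\pi K}+\pi Kv^2\Big)\Big).
\]
This is the Laplace transform, at $2\pi t$, of the multiset in Theorem~\ref{thm:c}. The continuity theorem for Laplace transforms gives convergence of the counting measures, and hence of the ordered eigenvalues.

\emph{The central charge.} We have
\[
\cG(t)=-\log\big(\sqrt{2\pi Kt}\,\eta(it)^2\big)-\pi t/6,
\]
and $\sqrt t\,\eta(it)^2$ is invariant under $t\mapsto1/t$. Apply \eqref{eq:all} to both sides of $Z^{0,0}_{L,2L}=Z^{0,0}_{2L,L}$. With $f_L:=L^{-1}\log\lambda_L$, this gives
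\[
2L^2(f_L-f_{2L})\to\cG(1/2)-\cG(2)=\pi/4.
\]
Summing over the scales $2^kL$ gives $f_L-f=(\pi/6+o(1))L^{-2}$. This proves Theorem~\ref{thm:c}.

Finally, $\lambda_L^M=e^{fLM+\pi t/6+o(1)}$. Summing \eqref{eq:all} over $p$ and $q$ now gives Theorem~\ref{thm:Z}.
\end{proof}

\end{document}
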